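\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator\curl{curl}
\DeclareMathOperator\dive{div}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pat}{\partial_t}
\newcommand{\loc}{_{\mathrm{loc}}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}

\title[The limit trajectory of a small rigid body]{The limit trajectory of a small rigid body\\ in 3D incompressible flows}
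\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A rigid body of size $\ep$ moves freely in a viscous incompressible fluid in $\RR^3$. It is known that the fluid no longer feels the body when $\ep\to0$. We determine the limit motion of the body itself, for arbitrary data of finite energy. If the mass is $o(\ep^2)$, and in particular if the density is bounded, the center of mass converges for all times, along a subsequence, to a particle trajectory of the limiting Leray solution. This is true whether or not that solution has singularities. As long as the limit satisfies the energy equality, the same holds for masses $o(\ep)$, and a ball of mass proportional to $\ep$ obeys the Stokes drag law. Heavier bodies keep their initial velocity. The results concern suitable weak solutions of the coupled system, which we construct for all data.
\end{abstract}

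\maketitle

\section{Introduction and statement of results}

The velocity of a fluid is commonly measured by following small solid particles placed in it. This relies on two principles: a small particle does not disturb the flow, and it is carried by the flow. For weak solutions of the three-dimensional Navier--Stokes equations the first principle is now well understood. The second has been proved only for smooth flows and well-prepared data. In this paper we prove it for general data of finite energy and for all times.

The fluid has density $1$ and, after a change of units, viscosity $1$. Initially the body occupies a set $\cS^\ep_0$, the closure of a smooth bounded domain with connected complement and with barycenter at the origin. Its shape may depend on $\ep$. We only require that, for some fixed $\kappa>0$,
\begin{equation}\label{shape}
\cS_0^\ep\subset\overline B(0,\ep),\qquad |\cS_0^\ep|\geq\kappa\ep^3 .
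\end{equation}
The body is homogeneous, with mass $m_\ep>0$ and inertia matrix $\cJ_\ep(t)$. At time $t$ it occupies $\cS^\ep(t)=h_\ep(t)+\cR_\ep(t)\cS_0^\ep$, where $h_\ep(0)=0$, $\cR_\ep(0)=\mathrm{Id}$ and $\cR_\ep'\cR_\ep^Tx=\omega_\ep\times x$. The fluid occupies $\cF^\ep(t)=\RR^3\setminus\cS^\ep(t)$. Let $Du$ be the symmetric part of $\na u$, let $\mathbb T_\ep=2Du_\ep-P_\ep\,\mathrm{Id}$, and let $\mathbf n$ be the normal pointing into the body. The equations are
\begin{equation}\label{system}
\begin{gathered}
\pat u_\ep+u_\ep\cdot\na u_\ep-\Delta u_\ep+\na P_\ep=0,\quad \dive u_\ep=0\quad\text{in }\cF^\ep(t),\\
u_\ep=h_\ep'+\omega_\ep\times(x-h_\ep)\quad\text{on }\cS^\ep(t),\\
m_\ep h_\ep''=-\int_{\partial\cS^\ep(t)}\mathbb T_\ep\mathbf n,\qquad
(\cJ_\ep\omega_\ep)'=-\int_{\partial\cS^\ep(t)}(x-h_\ep)\times\mathbb T_\ep\mathbf n .
\end{gathered}
\end{equation}
The second line contains the no-slip condition and extends $u_\ep$ to $\RR^3$. The global density $\varrho_\ep$ equals $1$ in the fluid and $m_\ep/|\cS_0^\ep|$ in the body. The initial velocity $u_\ep^0\in L^2(\RR^3)$ is divergence free and satisfies $Du_\ep^0=0$ in $\cS_0^\ep$. We set
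$$
q_\ep=(h_\ep',\ep\omega_\ep),\qquad \tau_\ep=\frac{m_\ep}\ep,\qquad E_\ep=\int_{\RR^3}\varrho_\ep(0)|u_\ep^0|^2 .
$$
Up to a constant, $\tau_\ep$ is the Stokes relaxation time of the body. We drop the index $\ep$ when $\ep$ is fixed.

\begin{defi}\label{defweak}
A weak solution of \eqref{system} consists of a Lipschitz rigid motion $(h,\cR)$ and a divergence free field $u\in C^0_w(\RR_+;L^2)\cap L^2\loc(\RR_+;H^1)$, with $u(0)=u^0$ and $u=h'+\omega\times(x-h)$ on $\cS(t)$, such that
\begin{equation}\label{weak}
\frac d{dt}\int\varrho u\cdot\varphi=\int\varrho u\cdot(\pat\varphi+u\cdot\na\varphi)-2\int Du:D\varphi
\end{equation}
for all Lipschitz, compactly supported, divergence free $\varphi$ with $D\varphi=0$ in $\cS(t)$, and such that
\begin{equation}\label{energy}
\int\varrho|u(t)|^2+2\int_0^t\|\na u\|_{L^2}^2\leq E\qquad\text{for all }t\geq0 .
\end{equation}
\end{defi}

The existence of such solutions is classical \cite{Serre,GLS}. Following \cite{CKN}, we call a weak solution \emph{suitable} if it satisfies the local energy inequality
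\begin{multline}\label{leiformal}
\frac d{dt}\int\varrho|u|^2\zeta+4\int\zeta|Du|^2\\
\leq\int\varrho|u|^2(\pat\zeta+u\cdot\na\zeta)-4\int(Du\,u)\cdot\na\zeta+2\int Pu\cdot\na\zeta
\end{multline}
for test functions $\zeta\geq0$ that are constant in $x$ on $B(h(t),3\ep)$. A priori the pressure is only a distribution in time, and the meaning of the last term is given in Definition \ref{defsuit}. Strong solutions are suitable, and the class is never empty.

\begin{teo}\label{thexist}
For every body and every initial velocity as above, there exists a global suitable weak solution of \eqref{system}.
\end{teo}

Let us recall what is known about the limit $\ep\to0$. In dimension two, convergence of the fluid velocity to a solution of the Navier--Stokes equations was proved by Lacave and Takahashi \cite{LT} for a disk and small data, and by He and Iftimie \cite{HI2} for dense bodies. As observed in \cite{HI2}, the center of the disk in \cite{LT} converges, but its limit is not identified. In dimension three, He and Iftimie \cite{HI3} proved convergence of the fluid velocity when $m_\ep/\ep^3\to\infty$. He and Su \cite{HS} treated a constant density, and Feireisl, Roy and Zarnescu \cite{FRZ} obtained a result that is independent of the density. These papers do not give the limit motion of the body.

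That question was taken up by Bravin and Ne\v casov\'a. In dimension three they showed that the body keeps its initial velocity if $m_\ep/\ep^{1/2}\to\infty$ \cite{BN1}. They also showed in \cite{BN2} that a light body (under \eqref{shape}, one with $m_\ep=o(\ep)$) follows the flow, provided that the limit is a classical solution and that the initial data converge faster than a power of $\ep$. Bravin, Feireisl, Roy and Zarnescu \cite{BFRZ} extended this to a growing number of balls, again for a classical limit, with an initial relative energy $o(\ep)$. The results of \cite{BN2,BFRZ} apply to all weak solutions of the coupled system, and \cite{BN2} allows somewhat thinner bodies than \eqref{shape}. Both use the relative energy method. Since the Sobolev inequality only gives $|h_\ep'|\leq C\ep^{-1/2}\|\na u_\ep\|_{L^2}$, this method has to keep the energy of the error below $\ep$. It therefore gives no information for general $L^2$ data, or after a first singularity.

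We assume only that, for some divergence free $u_0\in L^2(\RR^3)$,
\begin{equation}\label{data}
\sqrt{\varrho_\ep(0)}\,u_\ep^0\to u_0\quad\text{strongly in }L^2(\RR^3),
\end{equation}
with no rate. Every such $u_0$ can be obtained in this way. Our main result is the following.

\begin{teo}\label{thmain}
Let $(u_\ep,h_\ep,\cR_\ep)$ be suitable weak solutions of \eqref{system}. Assume \eqref{shape}, \eqref{data} and $m_\ep/\ep^2\to0$. Then, along a subsequence,
\begin{equation}\label{conv}
u_\ep\to u\quad\text{weakly in }L^2\loc(\RR_+;H^1)\text{ and strongly in }L^2\loc(\RR_+\times\RR^3),
\end{equation}
where $u$ is a suitable Leray solution of the Navier--Stokes equations in $\RR^3$ with initial data $u_0$. Moreover $h_\ep\to h$ locally uniformly on $\RR_+$, $h_\ep'\to h'$ locally in measure, and
\begin{equation}\label{tracer}
h(t)=\int_0^tu(s,h(s))\,ds\qquad\text{for all }t\geq0 .
\end{equation}
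\end{teo}

The condition on the mass allows every density that is $o(1/\ep)$, with no lower bound. Equation \eqref{tracer} makes sense because Leray solutions belong to $L^1\loc(\RR_+;C_0(\RR^3))$. This fact, and the existence of particle trajectories, go back to Foias, Guillop\'e and Temam \cite{FGT1,FGT2}. Theorem \ref{thmain} says that an actual small body follows such a trajectory, even if it passes through singular points of $u$.

The next theorem shows that the transition between passive and ballistic motion takes place at $m_\ep\sim\ep$.

\begin{teo}\label{thmass}
Let $(u_\ep,h_\ep,\cR_\ep)$ be suitable weak solutions satisfying \eqref{shape} and \eqref{data}. Assume that $q_\ep(0)\to(\ell_0,0)$ and $m_\ep/\ep\to\tau\in[0,\infty]$. Along a subsequence, \eqref{conv} holds for a Leray solution $u$ with initial data $u_0$. In cases (i) and (ii) below, let $T$ be a time such that
\begin{equation}\label{eneq}
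\|u(T)\|_{L^2}^2+2\int_0^T\|\na u\|_{L^2}^2=\|u_0\|_{L^2}^2 .
\end{equation}
Then, along a further subsequence:
\begin{enumerate}[(i)]
\item If $\tau=0$, then $h_\ep\to h$ strongly in $W^{1,1}(0,T)$ and $h'=u(t,h)$.
\item If $0<\tau<\infty$ and $\cS_0^\ep=\overline B(0,\ep)$, then $h_\ep\to h$ in $C^1([0,T])$ and
$$\tau h''=6\pi\bigl(u(t,h)-h'\bigr),\qquad h(0)=0,\quad h'(0)=\ell_0 .$$
\item If $\tau=\infty$, then $h_\ep'\to\ell_0$ locally uniformly on $\RR_+$.
\end{enumerate}
\end{teo}

Part (iii) improves the condition $m_\ep\gg\ep^{1/2}$ of \cite{BN1} to $m_\ep\gg\ep$ for these solutions, and (ii) shows that this is optimal. Both theorems rest on an estimate of the velocity of the body in $L^1$ with respect to time. Its simplest form bounds the length of the path of the body, uniformly in its size, shape and mass.

\begin{teo}\label{thlength}
There is a constant $C$, depending only on $\kappa$, such that every suitable weak solution satisfies, for all $0\leq t_0<t_1$,
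$$
\int_{t_0}^{t_1}|q|+\tau\sup_{[t_0,t_1]}|q|\leq C\Bigl(\tau|q(t_0)|+(t_1-t_0+\ep^2)^{\frac14}E^{\frac12}+\int_{t_0}^{t_1}\|\na u\|_{L^2}^2\Bigr),
\qquad \tau=\frac m\ep .
$$
\end{teo}

To prove it we work in a ball of radius $\ep/\sigma$ around the body, with $\sigma$ small and fixed. The local energy inequality bounds $\na u$ near the body by the size of $u$ in this ball. Conversely, the disturbance that the body creates in this ball is bounded by $\na u$ near the body, with a gain of $\sigma^{1/2}$. The two estimates close in a norm that is $L^2$ on time intervals of length $(\ep/\sigma)^2$ and $\ell^1$ over these intervals. In this norm all nonlinear terms are controlled by the dissipation.

Theorem \ref{thlength} only yields a limit path of bounded variation, which could have jumps or a Cantor part. To exclude them, we pass to the limit in the graphs of $h_\ep$, viewed as rectifiable curves in space-time. We show that the limit curve follows the flow at every regular point of $u$. By the theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}, the singular set has one-dimensional Hausdorff measure zero, so the curve covers no distance inside it. Partial regularity was applied to particle trajectories, in a different way, by Robinson and Sadowski \cite{RS}, who showed that almost every trajectory avoids the singular set.

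Section \ref{secnot} contains notation and an estimate for the heat equation. In Section \ref{seccut} we cut off test functions near the body and describe the pressure. Theorem \ref{thexist} is proved in Section \ref{secexist} and Theorem \ref{thlength} in Section \ref{secest}. Section \ref{secstrong} is devoted to the convergence of the fluid velocity, and Section \ref{seclim} to the proofs of Theorems \ref{thmain} and \ref{thmass}.

\section{Notation and preliminary results}\label{secnot}

We write $\|\cdot\|_r$ for the norm of $L^r(\RR^3)$, $L^{r,s}$ for the Lorentz spaces and $\PP$ for the Leray projector. We put $B_r=B(h(t),r)$, $d=|x-h(t)|$ and $g(t)=\|\na u(t)\|_2$. In Sections \ref{secnot}, \ref{seccut} and \ref{secest}, constants $C$ depend only on $\kappa$. We fix a radial function $\chi\in C_c^\infty(B(0,2);[0,1])$ equal to $1$ near $\overline B(0,1)$.

For $c\in\RR^3$ let $q_c=(h'-c,\ep\omega)$. It is a continuous function of time, because $u$ is weakly continuous. Let $M(t)$ be the $6\times6$ block diagonal matrix with blocks $\mathrm{Id}$ and $\cJ/(m\ep^2)$. By \eqref{shape}, half of the volume of the body lies at distance at least $\ep/C$ from any given line. Hence the eigenvalues of $M$ lie in $[1/C,1]$, and
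\begin{equation}\label{rigid}
\int_{\cS(t)}\varrho|u-c|^2=m\,q_c\cdot Mq_c,\qquad |q_c|\leq C\ep^{-\frac12}\|u-c\|_{L^6(\cS(t))} .
\end{equation}

Let $I=[t_0,t_1]$ and $\lambda>0$. Divide $I$ into consecutive intervals $I_k$ of length $\lambda^2$, the last one being possibly shorter. For a function $f(t)$ and a vector field $w(t,x)$, set
$$
[f]=\sum_k\|f\|_{L^2(I_k)},\qquad \tn w=\lambda^{-\frac12}\bigl[\,\|w\|_{L^2(B_\lambda)}\bigr].
$$
The second quantity depends on the curve $h$. By the H\"older inequality,
\begin{equation}\label{tnbounds}
C^{-1}\lambda^{-3}\int_I\int_{B_\lambda}|w|\leq\tn w\leq C(|I|+\lambda^2)\sup_{t\in I}\|w\|_{L^\infty(B_\lambda)} .
\end{equation}
A translation in time at most doubles $[f]$. Therefore convolution with an integrable function is bounded for this norm. Finally, let $\cD f(t)=\int_{t_0}^te^{(t-s)\Delta}f(s)\,ds$.

The following lemma is a variant of an estimate of Yamazaki \cite{Ya}.

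\begin{lem}\label{lemheat}
If $U=e^{(t-t_0)\Delta}\varphi+\cD\PP N$, then
$$
\tn U+\int_I\|U\|_\infty\leq C(|I|+\lambda^2)^{\frac14}\|\varphi\|_2+C\int_I\|N\|_{L^{3/2,1}} .
$$
\end{lem}

\begin{proof}
Let $W$ be zero for $t<s$ and be given by the heat semigroup for $t>s$. Then $\|W(t)\|_\infty$ is nonincreasing for $t>s$. An interval $I_k$ that starts after $s+\lambda^2$ thus contributes at most $C\int_{I_{k-1}}\|W\|_\infty$ to $\tn W$. Hence
\begin{equation}\label{caloric}
\tn W\leq C\lambda^{-\frac12}\|W\|_{L^2(s,s+2\lambda^2;L^2)}+C\int_s^{t_1}\|W\|_\infty .
\end{equation}
Together with $\|e^{t\Delta}\varphi\|_\infty\leq Ct^{-3/4}\|\varphi\|_2$, this treats the term containing $\varphi$.

If $|N|\leq\one_A$, then $\|e^{t\Delta}\PP N\|_\infty\leq C\min(t^{-3/2}|A|,t^{-3/4}|A|^{1/2})$, and the integral of this function over $t>0$ is $C|A|^{2/3}$. Summing over the dyadic level sets of a general $N$, we get
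$$\int_0^\infty\|e^{t\Delta}\PP N\|_\infty\,dt\leq C\|N\|_{L^{3/2,1}} .$$
We also have $\|e^{t\Delta}\PP N\|_2\leq Ct^{-1/4}\|N\|_{3/2}$. We apply \eqref{caloric} to $W=\one_{t>s}e^{(t-s)\Delta}\PP N(s)$ and integrate in $s$.
\end{proof}

The Sobolev embedding $\dot H^1\subset L^{6,2}$ and the H\"older inequality in Lorentz spaces give
\begin{equation}\label{lorentz}
\|w_1\cdot\na w_2\|_{L^{3/2,1}}\leq C\|w_1\|_{L^{6,2}}\|\na w_2\|_2\leq C\|\na w_1\|_2\|\na w_2\|_2 .
\end{equation}
A Leray solution satisfies the Duhamel formula from every initial time. So Lemma \ref{lemheat} and a density argument recover the fact that it belongs to $L^1\loc(\RR_+;C_0)$.

\section{Cut-off near the rigid body and the pressure}\label{seccut}

In this section $u$ is a weak solution. As in \cite{HI3}, we use test functions that vanish on the body. As in \cite{FRZ,BN2}, we construct them with a Bogovski\u\i\ operator $\mathcal B$. On an annulus, $\mathcal B$ is a linear right inverse of the divergence on functions of mean zero. It is bounded from $H_0^k$ to $H_0^{k+1}$ for $k\geq0$ and preserves $C_c^\infty$; see \cite[Section III.3]{Galdi}.

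Let $\chi_\ep=\chi((x-h)/\ep)$, and transport $\mathcal B$ from $\{1<|x|<2\}$ to $B_{2\ep}\setminus\overline B_\ep$ by translation and dilation. For a field $\varphi$ that is divergence free in $B_{2\ep}$, set
$$
L\varphi=\chi_\ep\varphi-\mathcal B(\varphi\cdot\na\chi_\ep),\qquad \|\varphi\|_*=\|\na\varphi\|_{L^2(B_{2\ep})}+\|\varphi\|_{L^6(B_{2\ep})} .
$$
The field $L\varphi$ is divergence free, supported in $\overline B_{2\ep}$ and equal to $\varphi$ on $B_\ep$. In particular it has mean zero. If $\varphi$ does not depend on time, then $\pat L\varphi=L(h'\cdot\na\varphi)-h'\cdot\na L\varphi$. By scaling,
\begin{equation}\label{Lest}
\|L\varphi\|_2\leq C\|\varphi\|_{L^2(B_{2\ep})},\quad\|\na L\varphi\|_2\leq C\|\varphi\|_*,\quad\|\pat L\varphi\|_2\leq C|h'|\,\|\varphi\|_* .
\end{equation}
(For example, the data $u_\ep^0=u_0-Lu_0$ satisfy \eqref{data}.) Define
$$
\Theta(\varphi)=\int\na u:\na L\varphi+\int(u\cdot\na u)\cdot L\varphi-\int u\cdot\pat L\varphi ,
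$$
and define divergence free distributions $z$, $v$ and $F$ on $\RR^3$ by
$$
\langle z,\varphi\rangle=\int u\cdot L\PP\varphi,\qquad v=u-z,\qquad\langle F,\varphi\rangle=\Theta(\PP\varphi).
$$
Let $\Gamma$ be the fundamental solution of $\Delta$ and let $K_x=\na\Gamma(\cdot-x)$. Put $p_0=(-\Delta)^{-1}\dive\dive(u\otimes u)$ and, for $d>2\ep$,
$$
\psi(t,x)=-\int u\cdot LK_x,\qquad p_1(t,x)=-\Theta(K_x),\qquad p=p_0+p_1 .
$$
The functions $\psi$ and $p_1$ are harmonic in $x$. To measure these objects we use
$$
\gamma=\|\na u\|_{L^2(B_{2\ep})},\quad\Phi=\gamma\bigl(1+\ep^{\frac12}\|u\|_{L^6(B_{2\ep})}\bigr),\quad a=\inf_{c\in\RR^3}\|u-c\|_{L^2(B_{2\ep}\setminus B_\ep)} .
$$

\begin{lem}\label{lemcut}
The field $v$ is weakly continuous in $L^2$, and
\begin{gather}
\|v\|_2\leq CE^{\frac12},\qquad\|z\|_2\leq C\ep\gamma,\qquad|\Theta(\varphi)|\leq C\Phi\|\varphi\|_*,\label{zest}\\
|\na^j\psi|\leq C\ep^{\frac32}a\,d^{-2-j},\qquad|\na^jp_1|\leq C\ep^{\frac12}\Phi\,d^{-2-j}\qquad(d\geq3\ep,\ j\leq2).\label{psiest}
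\end{gather}
Moreover,
\begin{align}
\pat v-\Delta u+\PP(u\cdot\na u)&=F&&\text{in }\RR^3,\label{eqv}\\
\pat(u+\na\psi)+u\cdot\na u-\Delta u+\na p&=0&&\text{for }d>2\ep.\label{eqext}
\end{align}
\end{lem}

\begin{proof}
For divergence free $\varphi$ we have $\int v\cdot\varphi=\int u\cdot(\varphi-L\varphi)$, and $\varphi-L\varphi$ vanishes on the body. This gives the bound on $v$ and its weak continuity. Using $\varphi-L\varphi$ in \eqref{weak} gives \eqref{eqv}.

Since $L\varphi$ and $\pat L\varphi$ have mean zero, we may subtract any constant from $u$ in the definitions of $z$ and $\psi$ and in the last term of $\Theta$. The rest of \eqref{zest} then follows from \eqref{Lest}, \eqref{rigid}, the Poincar\'e inequality and $\|L\varphi\|_3\leq C\ep^{1/2}\|\na L\varphi\|_2$.

For $d\geq3\ep$ we have $\|K_x\|_*\leq C\ep^{1/2}d^{-2}$, which bounds $p_1$. To bound $\psi$, write $K_x=\na H$ with $H(h)=0$, so that $|H|\leq C\ep d^{-2}$ on $B_{2\ep}$. Then
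$$\psi=\int(u-c)\cdot\bigl(H\na\chi_\ep+\mathcal B(K_x\cdot\na\chi_\ep)\bigr).$$
The second factor is supported in the annulus and has $L^2$ norm at most $C\ep^{3/2}d^{-2}$. Derivatives in $x$ are treated in the same way.

Finally, if $\varphi\in C_c^\infty(\{d>2\ep\})$, then $\PP\varphi=-\int K_x\dive\varphi(x)\,dx$ on $B_{2\ep}$. Hence $z=-\na\psi$ and $F=-\na p_1$ for $d>2\ep$, and \eqref{eqv} becomes \eqref{eqext}.
\end{proof}

The pressure is therefore $P=p+\pat\psi$. Separating the time derivative of a harmonic function from the pressure in a local energy inequality is an idea of Wolf \cite{Wolf}.

We call \emph{weight} a function $\zeta\geq0$ that is smooth and compactly supported in $x$, Lipschitz in $t$ together with its $x$-derivatives (all locally uniformly in $t$), and such that $\na\zeta=0$ on $B_{3\ep}$. Suppose that $\pat u$ is locally square integrable. Then \eqref{eqext} gives
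\begin{multline}\label{flux}
2\int\pat\psi\,u\cdot\na\zeta=\frac d{dt}\int\psi(2u+\na\psi)\cdot\na\zeta-\int\psi(2u+\na\psi)\cdot\pat\na\zeta\\
+2\langle u\cdot\na u-\Delta u+\na p,\psi\na\zeta\rangle .
\end{multline}
Indeed, the two sides differ by $\int(\pat\psi\na\psi-\psi\na\pat\psi)\cdot\na\zeta$. This integral vanishes, because the field in parentheses is divergence free for $d>2\ep$ and is $O(d^{-5})$, so that it has no flux through the spheres around the body. The right-hand side of \eqref{flux} makes sense for every weak solution, and we use it to interpret \eqref{leiformal}. Set
\begin{align*}
\cE_\zeta(w)&=\int\varrho|w|^2\zeta-\int\psi(2w+\na\psi)\cdot\na\zeta,\\
\cQ_\zeta(w)&=\int\varrho|w|^2(\pat\zeta+u\cdot\na\zeta)-4\int(Du\,w)\cdot\na\zeta+2\int p\,w\cdot\na\zeta\\
&\qquad-\int\psi(2w+\na\psi)\cdot\pat\na\zeta+2\langle u\cdot\na u-\Delta u+\na p,\psi\na\zeta\rangle .
\end{align*}

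\begin{defi}\label{defsuit}
A weak solution is suitable if, for every weight $\zeta$, the inequality
\begin{equation}\label{lei}
\frac d{dt}\cE_\zeta(w)+4\int\zeta|Du|^2\leq\cQ_\zeta(w)
\end{equation}
holds with $w=u$, in integrated form on $[s,t]$, for $s=0$ and almost every $s>0$, and for almost every $t>s$.
\end{defi}

\begin{lem}\label{lemgal}
A suitable solution satisfies \eqref{lei} with $w=u-c$ for every $c\in\RR^3$.
\end{lem}

\begin{proof}
Consider the identity
$$
\frac d{dt}\int(\varrho u\cdot\varphi-\psi\dive\varphi)=\int\bigl(\varrho u\cdot(\pat\varphi+u\cdot\na\varphi)-2Du:D\varphi+p\dive\varphi-\psi\,\pat\dive\varphi\bigr).
$$
It holds for the test fields of Definition \ref{defweak}, and by \eqref{eqext} for test fields supported in $\{d>2\ep\}$. The field $\zeta c$ is a sum of two such fields, as one sees by applying to $c\cdot\na\zeta$ the Bogovski\u\i\ operator of a large annulus $\{5\ep/2<d<R\}$. Add to \eqref{lei} the identity for $\varphi=-2\zeta c$, and $|c|^2$ times the conservation of mass $\frac d{dt}\int\varrho\zeta=\int\varrho(\pat\zeta+u\cdot\na\zeta)$. This gives the claim.
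\end{proof}

\section{Existence of suitable solutions}\label{secexist}

We prove Theorem \ref{thexist} by regularizing the transport velocity in the frame of the body. Here $\ep$ is fixed. Let $H$ be the space of divergence free $L^2$ fields that are rigid on $\cS_0$, with the scalar product $(\cdot,\cdot)$ of $L^2(\varrho(0)\,dy)$, and let $V=H\cap H^1$. It is classical that $V\cap C_c^\infty$ is dense in $H$; see \cite{Galdi2}. Choose orthogonal projections $\Pi_n$ onto increasing finite-dimensional subspaces of $V\cap C_c^\infty$ with dense union. If $\Pi_nw=\ell+\Omega\times y$ on $\cS_0$, set
$$\beta=\Pi_nw-\ell-\chi(y/n)\,\Omega\times y .$$
For large $n$ this field is bounded, divergence free and zero on $\cS_0$. Consider the problem
$$
(\pat w+\beta\cdot\na w+\Omega\times w,\varphi)+2\int Dw:D\varphi=0\quad\forall\varphi\in V,\qquad w(0)=\Pi_nu^0 .
$$
The nonlinear term is bilinear and bounded from $H\times V$ to $L^2$, and it is orthogonal to $w$. The standard theory of semilinear parabolic equations gives a global solution $w_n\in H^1\loc(\RR_+;H)\cap C^0(\RR_+;V)$, which satisfies the energy equality.

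For $\varphi\in V\cap C_c^\infty$, the functions $(w_n,\varphi)$ are bounded in $H^1\loc(\RR_+)$. Along a subsequence, therefore, $w_n(t)\rightharpoonup w(t)$ and $\Pi_nw_n(t)\rightharpoonup w(t)$ in $H$ for every $t$. Also $w_n\to w$ weakly in $L^2(0,T;V)$, and hence strongly in $L^2(0,T;L^r\loc)$ for $r<6$. Define the rigid motion by $\cR_n'y=\cR_n(\Omega_n\times y)$ and $h_n'=\cR_n\ell_n$. It converges locally uniformly to some $(h,\cR)$, and its derivative converges pointwise and boundedly. Let $u_n$, $b_n$ and $u$ be the fields $w_n$, $\Pi_nw_n$ and $w$ in the fixed frame; for instance $u_n=\cR_nw_n(\cR_n^T(x-h_n))$. Passing to the limit in the frame of the body and changing variables, we see that $(u,h,\cR)$ is a weak solution.

It remains to prove \eqref{lei}. The density $\varrho_n$ is transported by $b_n$. The field $u_n$ satisfies \eqref{weak} with $b_n\cdot\na\varphi$ in place of $u\cdot\na\varphi$, and with the additional term $\int u_n\cdot(r_n\cdot\na\varphi)$ on the right, where
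$$r_n=\bigl(1-\chi((x-h_n)/n)\bigr)\,\omega_n\times(x-h_n).$$
We repeat the construction of Section \ref{seccut} with $b_n\cdot\na u_n$ in place of $u\cdot\na u$. For $\varphi\in C_c^\infty$, the field $\PP\varphi$ can still be used in the additional term. Indeed its gradient is $O(|x|^{-4})$, and one approximates it by truncating its vector potential. We obtain \eqref{eqext} for $2\ep<|x-h_n|<n$, where $p_n$ contains the further term $-\int u_n\cdot(r_n\cdot\na K_x)$. By the Cauchy--Schwarz inequality this term is $O(n^{-1/2})$ on bounded sets.

Let $\zeta$ be a weight for $u$, and let $\zeta_n=\zeta(t,x-h_n+h)$. Since $\pat u_n$ is locally square integrable, we can test the equation with $\zeta_nu_n$, after splitting this field as in Lemma \ref{lemgal}. Using \eqref{flux}, we obtain for large $n$ the relation \eqref{lei} for $u_n$, with equality and with transport velocity $b_n$.

We now let $n\to\infty$. Locally in the region $d\geq3\ep$, the functions $\psi_n$ and their $x$-derivatives converge pointwise and boundedly, and $p_n\rightharpoonup p$ in $L^2_tL^{3/2}_x$. Moreover $b_n\rightharpoonup u$ weak$*$ in $L^\infty_tL^2_x$, and $u_n\to u$ in $L^2(0,T;L^4\loc)$. Each term of $\cQ_{\zeta_n}$ is thus a product of one weakly convergent factor and of strongly convergent ones, and its time integral passes to the limit. The quantity $\cE_{\zeta_n}$ converges at $t=0$ and, along a subsequence, at almost every time. The dissipation is lower semicontinuous. This proves Theorem \ref{thexist}.

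\section{Estimate of the velocity of the body}\label{secest}

Given $\lambda>0$, $c\in\RR^3$ and $I=[t_0,t_1]$, we define
\begin{gather*}
U=e^{(t-t_0)\Delta}v(t_0)-\cD\PP(u\cdot\na u),\qquad e_c=\int_{B_\lambda}\varrho|u-c|^2,\\
n_c=\|\na u\|_{L^2(B_\lambda)}^2+\|u-c\|_{L^6(B_\lambda)}^2+\|p_0\|_{L^3(B_\lambda)} .
\end{gather*}
One may think of $U$ as the ambient flow and of $u-U$ as the disturbance due to the body.

\begin{prop}\label{propkey}
There are $\sigma_0>0$ and $C$, depending only on $\kappa$, with the following property. Let $u$ be a suitable weak solution, $0<\sigma\leq\sigma_0$, $\lambda=\ep/\sigma$ and $|c|\leq1/\lambda$. For $t_0=0$ and almost every $t_0>0$, and for every $t_1>t_0$,
\begin{multline}\label{key}
\sigma^{\frac12}\Bigl(\int_I|q_c|+\tau\sup_I|q_c|\Bigr)+\sigma^{-\frac12}\tn{u-U}\\
\leq C\Bigl(\sigma^{\frac12}\tau|q_c(t_0)|+\tn{U-c}+\bigl(\lambda e_c(t_0)\bigr)^{\frac12}\Bigr)+C_\sigma\int_In_c ,
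\end{multline}
where $C_\sigma$ depends only on $\kappa$ and $\sigma$.
\end{prop}

\begin{proof}
Under the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$, $m\mapsto m/\lambda^3$, every term of \eqref{key} is divided by $\lambda$. We may therefore assume that $\lambda=1$, $\ep=\sigma\leq1/6$ and $|c|\leq1$. Then $\tau=m/\sigma$. In this proof we write $q$ and $n$ for $q_c$ and $n_c$. Set $w=u-c$, $\theta=\chi(2(x-h))$ and
$$
G=\|\na(\theta w)\|_2,\qquad f=\|w\|_{L^2(B_1)},\qquad Y=\|\theta w\|_{L^2(\cF(t))} .
$$
The Sobolev inequality and \eqref{rigid} give
\begin{equation}\label{basic}
Y\leq f,\qquad Y+\gamma+\sigma^{\frac12}|q|\leq CG,\qquad\Phi\leq C(G+G^2),\qquad G^2+f^2\leq Cn .
\end{equation}

\medskip\noindent\emph{Step 1: the disturbance.} We claim that
\begin{equation}\label{dist}
\tn{u-U}\leq C\sigma^{\frac12}[G]+C\int_In .
\end{equation}
By \eqref{eqv}, $u-U=z+\cD\Delta z+\cD F$. By \eqref{zest}, $\|z\|_2\leq C\sigma G$. The field $\cD\Delta(\one_{I_j}z)$ has norm at most $\|z\|_{L^2(I_j;L^2)}$ in $L^2(I;L^2)$. On $I_k$ with $k\geq j+2$, it is bounded pointwise by $C(k-j)^{-7/4}\|z\|_{L^2(I_j;L^2)}$. Summing in $k$ and $j$ gives $\tn z+\tn{\cD\Delta z}\leq C\sigma[G]$.

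Next, we have $\|\varphi\|_*\leq C\sigma^{1/2}(\|\na\varphi\|_3+\|\varphi\|_\infty)$ and $\|\varphi\|_*\leq C\|\na\varphi\|_2$. By \eqref{zest} and duality, at each fixed time the distribution $F$ satisfies
$$
\|e^{r\Delta}F\|_2\leq C\sigma^{\frac12}r^{-\frac34}\Phi,\qquad\|e^{r\Delta}F\|_\infty\leq C\sigma^{\frac12}r^{-\frac32}\Phi,\qquad\int_0^\infty\|e^{r\Delta}F\|_2^2\,dr\leq C\Phi^2 .
$$
At times when $G\leq1$ we have $\Phi\leq CG$. The function $\min(r^{-3/4},r^{-3/2})$ is integrable, so the first two bounds give $\tn{\cD(\one_{G\leq1}F)}\leq C\sigma^{1/2}[G]$. At times $s$ when $G>1$ we have $\Phi\leq Cn$, and the last two bounds give $\tn{\one_{t>s}e^{(t-s)\Delta}F(s)}\leq Cn(s)$. Integrating in $s$ completes the proof of \eqref{dist}.

\medskip\noindent\emph{Step 2: the local energy.} We apply Lemma \ref{lemgal} with $\zeta=\theta^2$ and write $\cE=\cE_\zeta(w)$. On the support of $\na\zeta$, \eqref{psiest} gives $|\na^j\psi|\leq C\sigma^{3/2}Y$ and $|p_1|\leq C(G+n)$. In particular,
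\begin{equation}\label{Eequiv}
\cE=m\,q\cdot Mq+\bigl(1+O(\sigma^{\frac32})\bigr)Y^2 .
\end{equation}
To estimate $\cQ_\zeta(w)$ we use $\pat\zeta=-h'\cdot\na\zeta$, $|\na\zeta|\leq C\theta$, $|h'|\leq1+|q|$ and $\|\theta\na w\|_2\leq G+Cf$. Its five terms are bounded, in order, by constant multiples of
\begin{gather*}
Y\|w\|_{L^6(B_1)}\bigl(\|w\|_{L^3(B_1)}+|q|\bigr),\qquad f(G+f),\qquad Y(G+n),\\
Yf(1+|q|),\qquad Y(G+f+n).
\end{gather*}
In the last term we wrote $u\cdot\na u=w\cdot\na w+c\cdot\na w$, and moved the derivatives in $\Delta w$ and $\na p$ onto $\psi\na\zeta$. By \eqref{basic}, $\cQ_\zeta(w)\leq Cf(G+f)+C_\sigma nY$. Korn's inequality gives $G^2\leq4\int\zeta|Du|^2+Cf^2$. Hence
\begin{equation}\label{Eineq}
\cE'+\tfrac12G^2\leq Cf^2+C_\sigma nY .
\end{equation}
Here $\cE$ agrees almost everywhere with a function of bounded variation, and \eqref{Eineq} is an inequality between measures. We take $t_0$ such that $\cE(t_0+)\leq\cE(t_0)$. This holds for $t_0=0$ and for almost every $t_0$.

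\medskip\noindent\emph{Step 3: the momentum of a heavy body.} When $\tau$ is large, $\cE$ decays slowly and \eqref{Eineq} is not sufficient. Assume in this step that $\tau\geq1$. For $\xi=(\xi_1,\xi_2)\in\RR^6$ let $\varphi_\xi=L(\xi_1+\xi_2\times(x-h)/\sigma)$. This is a fixed function of $x-h$, and $|\varphi_\xi|+\sigma|\na\varphi_\xi|\leq C|\xi|$. Define $Z(t)\in\RR^6$ by $Z\cdot\xi=\int\varrho w\cdot\varphi_\xi$. Then $Z=mMq+O(\sigma^{3/2}Y)$. By \eqref{weak} and the conservation of mass,
$$Z'\cdot\xi=\int\varrho w\cdot\bigl((u-h')\cdot\na\varphi_\xi\bigr)-2\int Du:D\varphi_\xi .$$
The body does not contribute to the first integral. Indeed, with $y=x-h$, we have $\int_{\cS(t)}y=0$ and $(\omega\times y)\cdot(\xi_2\times(\omega\times y))=0$. Therefore $|Z'|\leq C\sigma^{1/2}G+C_\sigma n$.

Let $\tilde q=(mM)^{-1}Z$ and $b=(\sigma\,\tilde q\cdot M\tilde q)^{1/2}$. Then $m|\tilde q-q|\leq C\sigma^{3/2}Y$ and $\tau b=\sigma^{-1/2}(Z\cdot M^{-1}Z)^{1/2}$. For every $\eta\in\RR^3$ we have $\eta\cdot\cJ'\eta=-2\cJ\eta\cdot(\omega\times\eta)$. Since the second component of $q$ is parallel to $\omega$, it follows that
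$$|Z\cdot(M^{-1})'Z|=m^2|\tilde q\cdot M'\tilde q|\leq2|Z|\,|\omega|\,m|\tilde q-q|\leq C|Z|G^2 .$$
Thus $b$ is absolutely continuous, and
\begin{equation}\label{bineq}
\tau|b'|\leq CG+C_\sigma n,\qquad\tau\bigl|b-(\sigma\,q\cdot Mq)^{\frac12}\bigr|\leq C\sigma Y .
\end{equation}
The second inequality, \eqref{basic} and \eqref{Eequiv} yield
\begin{equation}\label{Eb}
b\leq CG,\qquad\cE=\tau b^2+Y^2+O(\sigma)(Y^2+b^2).
\end{equation}
None of these constants depends on the mass.

\medskip\noindent\emph{Step 4: a Lyapunov function.} Let $A\geq1$ be a constant to be chosen. If $\tau\geq A^2$, let $b$ be as in Step 3. If $\tau<A^2$, put $b=0$ instead. In both cases define $s\geq0$ by
$$s^2=\cE-(\tau-A^2)b^2 .$$
For $\sigma_0$ small, \eqref{Eequiv} and \eqref{Eb} show that the right-hand side is nonnegative and that
\begin{equation}\label{sbounds}
Y+Ab\leq Cs,\qquad s\leq CAG,
\end{equation}
with $C$ independent of $A$. Let $\delta(t)=\|f\|_{L^2(I_k)}$ for $t\in I_k$. If this norm vanishes, we replace it by a positive number that is sent to zero at the end. Set
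$$S=(s^2+\delta^2)^{\frac12},\qquad\Lambda=(\tau-A^2)b+AS .$$
The singular part of $\cE'$ is nonpositive. So the chain rule and \eqref{Eineq} give, inside each $I_k$,
$$
\Lambda'\leq(\tau-A^2)\,b'\,\frac{S-Ab}S+\frac A{2S}\Bigl(-\frac12G^2+Cf^2+C_\sigma nY\Bigr).
$$
The first term is present only if $\tau\geq A^2$. In that case $|s^2-A^2b^2|\leq C(Y^2+b^2)$ by \eqref{Eb}. Using \eqref{sbounds}, we get
$$|S-Ab|\leq\delta+C(Y+b)\leq\delta+CG,\qquad|S-Ab|\leq CS .$$
By \eqref{bineq}, the first term is therefore at most
$$C\,\frac{G(\delta+G)}S+C_\sigma n\leq C_1\frac{G^2}S+C\delta+C_\sigma n,$$
where $C_1$ does not depend on $A$. We fix $A=4(C_1+1)$ and obtain
\begin{equation}\label{lyap}
\Lambda'+\frac{G^2}S\leq C\Bigl(\frac{f^2}\delta+\delta\Bigr)+C_\sigma n .
\end{equation}
We have $\int_I(f^2/\delta+\delta)\leq2[f]$, and the upward jumps of $\Lambda$ at the endpoints of the $I_k$ add up to at most $A[f]$. Put
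$$X=\sigma^{\frac12}\tau|q(t_0)|+e_c(t_0)^{\frac12}+[f]+C_\sigma\int_In .$$
Since $s^2\leq\cE\leq Ce_c$, the second part of \eqref{bineq} gives $\Lambda(t_0+)\leq CX$. By \eqref{lyap}, the supremum of $\Lambda$, its positive variation and $\int_IG^2/S$ are all at most $CX$. As $\Lambda\geq0$, so is its total variation.

We now remove the factor $1/S$. By \eqref{sbounds}, $S\leq s^2/S+\delta\leq CG^2/S+\delta$. Also $G\leq G^2/S+S$. Hence $\int_I(S+G)\leq CX$. By \eqref{bineq}, the total variation of $\tau b$ is then at most $CX$, and consequently so is that of $S$. All the $I_k$ but the last have length one, so $\sum_k\sup_{I_k}S\leq CX$. The Cauchy--Schwarz inequality gives
$$[G]\leq\sum_k\Bigl(\sup_{I_k}S\Bigr)^{\frac12}\Bigl(\int_{I_k}\frac{G^2}S\Bigr)^{\frac12}\leq CX .$$
Finally, $\sigma^{1/2}\tau|q|\leq C\Lambda$. This follows from \eqref{bineq} and \eqref{sbounds} if $\tau\geq A^2$, and from \eqref{Eequiv} if $\tau<A^2$. We have proved that
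\begin{equation}\label{GX}
[G]+\sigma^{\frac12}\tau\sup_I|q|\leq CX .
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.} By \eqref{dist},
$$[f]=\tn{u-c}\leq\tn{U-c}+C\sigma^{\frac12}[G]+C\int_In .$$
We insert this in \eqref{GX}. The quantity $[G]$ is finite, and for $\sigma_0$ small it is absorbed by the left-hand side. Since $\sigma^{1/2}\int_I|q|\leq C[G]$, a second use of \eqref{dist} gives \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thlength}]
Take $c=0$ and $\sigma=\sigma_0$ in \eqref{key}. We have $e_0\leq E$ and $n_0\leq Cg^2$, and $\tn U$ is bounded by Lemma \ref{lemheat}, \eqref{lorentz} and \eqref{zest}. The resulting inequality extends to all $t_0$ by continuity of $q$.
\end{proof}

\section{Strong convergence of the fluid velocity}\label{secstrong}

From now on we consider suitable weak solutions satisfying \eqref{shape} and \eqref{data}, and $u$ denotes their limit. Constants may also depend on $\sup E_\ep$, on a final time $T$ and on fixed test functions, but not on $\ep$ or $\sigma$. By \eqref{energy}, $g_\ep$ is bounded in $L^2(\RR_+)$.

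The convergence to a Leray solution is known (see \cite{HI3,FRZ}). We derive it from Lemma \ref{lemcut} in the form that we need.

\begin{lem}\label{lemconv}
Along a subsequence, \eqref{conv} holds for a Leray solution $u$ with initial data $u_0$, and $v_\ep(t)\rightharpoonup u(t)$ in $L^2$ locally uniformly in $t$. Moreover,
\begin{equation}\label{limsup}
\|u(t)\|_2^2+2\limsup_{\ep\to0}\int_0^tg_\ep^2\leq\|u_0\|_2^2\qquad\text{for all }t\geq0 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{zest}, $\|u_\ep-v_\ep\|_2\leq C\ep g_\ep$ and $\|u_\ep\|_2\leq C(1+\ep g_\ep)$. Also $\|F_\ep\|_{H^{-2}}\leq C(\ep^{1/2}g_\ep+\ep g_\ep^2)$. Since $L^1\subset H^{-2}$, equation \eqref{eqv} gives
$$\|v_\ep(t)-v_\ep(s)\|_{H^{-2}}\leq C\bigl(|t-s|^{\frac12}+\ep\bigr).$$
The Arzel\`a--Ascoli argument yields the convergence of $v_\ep$. Hence $u_\ep\to u$ in $L^2(0,T;H^{-1}\loc)$, and \eqref{conv} follows by interpolation. We can now pass to the limit in \eqref{eqv}. For divergence free $\varphi\in L^2$,
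$$\int_{\cF^\ep(t)}u_\ep\cdot\varphi-\int v_\ep\cdot\varphi=\int_{\cF^\ep(t)}u_\ep\cdot L\varphi\to0$$
by \eqref{Lest}. This shows that $u(0)=u_0$ and $\|u(t)\|_2\leq\liminf\|u_\ep(t)\|_{L^2(\cF^\ep(t))}$. Then \eqref{limsup} follows from \eqref{energy} and \eqref{data}.
\end{proof}

A point $(t,x)$ with $t>0$ is \emph{regular} if $u$ is essentially bounded near it. Let $\Sigma$ be the set of the other points. We use the following theorem of \cite{CKN}: if a Leray solution, with its pressure $p_0\in L^{5/3}$, satisfies the local energy inequality, then $\Sigma$ has one-dimensional parabolic Hausdorff measure zero. In particular $\mathcal H^1(\Sigma)=0$ in $\RR^4$. On the regular set the local energy equality holds, and $u$ is continuous. The continuity follows from the Duhamel formula, since the kernel of $e^{t\Delta}\PP\dive$ is $O((|x|+\sqrt t)^{-4})$ and $u\otimes u$ is integrable.

The next proposition shows that the body cannot carry energy out of a singularity and dissipate it in the regular set.

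\begin{prop}\label{propdefect}
Assume that
\begin{equation}\label{light}
\tau_\ep\Bigl(1+\sup_{[0,T]}|q_\ep|\Bigr)\to0 .
\end{equation}
Then $u$ satisfies the local energy inequality in $(0,T)\times\RR^3$, and $\na u_\ep\to\na u$ strongly in $L^2\loc\bigl(((0,T)\times\RR^3)\setminus\Sigma\bigr)$.
\end{prop}

\begin{proof}
Let $\zeta\in C_c^\infty((0,T)\times\RR^3)$ be nonnegative. We use in \eqref{lei} the weight
$$\zeta_\ep=\zeta+\chi\Bigl(\frac{x-h_\ep}{3\ep}\Bigr)\bigl(\zeta(t,h_\ep)-\zeta\bigr).$$
It equals $\zeta$ outside $B_{6\ep}$. Inside this ball,
$$|\na\zeta_\ep|+\ep|\na^2\zeta_\ep|\leq C,\qquad|\pat\zeta_\ep|+\ep|\pat\na\zeta_\ep|\leq C(1+|h_\ep'|).$$
We obtain $4\iint\zeta_\ep|Du_\ep|^2\leq\int_0^T\cQ_{\zeta_\ep}(u_\ep)$. In the estimates below we omit the index $\ep$ on $g$, $a$, $\Phi$, $\psi$, $p_0$ and $p_1$. Recall that
$$|q_\ep|\leq C\ep^{-\frac12}g,\qquad a\leq C\min(1,\ep g),\qquad\Phi\min(1,\ep^{\frac12}g)\leq C\ep^{\frac12}g^2 .$$

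We first show that the terms containing $\psi$ or $p_1$ disappear. On $\{d\geq3\ep\}$, \eqref{psiest} gives
\begin{gather*}
\ep^{-1}\|\psi\|_{L^2}+\ep^{-\frac12}\|\psi\|_{L^3}+\|\na\psi\|_{L^2}\leq Ca,\\
\|p_1\|_{L^2}+\ep^{\frac12}\|\na p_1\|_{L^{3/2}}+\ep^{-\frac12}\|p_1\na\zeta_\ep\|_{L^{6/5}}\leq C\Phi .
\end{gather*}
We also have $\|u_\ep\cdot\na u_\ep\|_{3/2}+\|\na p_0\|_{3/2}\leq Cg^2$. It follows that
\begin{align*}
\Bigl|\int p_1u_\ep\cdot\na\zeta_\ep\Bigr|&\leq C\Phi\min(1,\ep^{\frac12}g),\\
\Bigl|\int\psi(2u_\ep+\na\psi)\cdot\pat\na\zeta_\ep\Bigr|&\leq Ca(1+|h_\ep'|),\\
|\langle u_\ep\cdot\na u_\ep-\Delta u_\ep+\na p_0+\na p_1,\psi\na\zeta_\ep\rangle|&\leq Ca(\ep^{\frac12}g^2+g+\Phi).
\end{align*}
Each right-hand side is at most $C\ep^{1/2}(1+g^2)$, which tends to zero in $L^1(0,T)$.

Next, the kinetic energy of the body is at most $C\tau_\ep g^2$. That of the fluid in $B_{6\ep}$ is at most $C\min(1,\ep^2g^2)\leq C\ep g$. Therefore
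$$\int_{B_{6\ep}}\varrho_\ep|u_\ep|^2|\pat\zeta_\ep|\leq C\tau_\ep(1+|q_\ep|)g^2+C\ep^{\frac12}(1+g^2),$$
which tends to zero in $L^1(0,T)$ by \eqref{light}.

The field $\one_{\cF^\ep}u_\ep$ is bounded in $L^\infty_tL^2_x\cap L^{10/3}_{t,x}$, so it converges to $u$ in $L^3\loc$. The part of $p_0$ generated by $\one_{\cF^\ep}u_\ep\otimes u_\ep$ converges weakly in $L^{5/3}$ to the pressure $P$ of $u$. The part generated by $\one_{\cS^\ep}u_\ep\otimes u_\ep$ has $L^2$ norm at most $C\ep^{1/2}g^2$, and is negligible. Since $\na\zeta_\ep$ is bounded, vanishes on the body and tends to $\na\zeta$ in measure, we conclude that
\begin{multline}\label{defect}
4\limsup_{\ep\to0}\iint\zeta|Du_\ep|^2\\
\leq\iint\Bigl(|u|^2(\pat\zeta+u\cdot\na\zeta)-4(Du\,u)\cdot\na\zeta+2Pu\cdot\na\zeta\Bigr).
\end{multline}
By lower semicontinuity, $u$ satisfies the local energy inequality. It takes the form used in \cite{CKN} because $2\int Du:\na(\zeta u)=\int\na u:\na(\zeta u)$.

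If $\zeta$ is supported in the regular set, the right-hand side of \eqref{defect} equals $4\iint\zeta|Du|^2$. Thus $Du_\ep\to Du$ strongly in $L^2\loc$ on that set. Korn's inequality and \eqref{conv} complete the proof.
\end{proof}

Wherever the gradients converge strongly, the error terms of Proposition \ref{propkey} vanish.

\begin{lem}\label{lemlocal}
Let $I$ be a compact interval and $O$ a ball such that $u_\ep\to u$ strongly in $L^2(I;H^1(2O))$. Let $I^\ep\subset I$ be intervals with $h_\ep(I^\ep)\subset O$. Fix $\sigma$ and $c$, and define $U_\ep$, $n_{c,\ep}$ and $\tn\cdot$ on $I^\ep$ with $\lambda=\ep/\sigma$. Then
$$\int_{I^\ep}n_{c,\ep}\to0\qquad\text{and}\qquad\tn{U_\ep-u}\to0 .$$
\end{lem}

\begin{proof}
Choose $\phi\in C_c^\infty(2O)$ equal to $1$ near $\overline O$. The part of $p_{0,\ep}$ generated by $\phi^2u_\ep\otimes u_\ep$ converges in $L^1(I;L^3)$. The other part is bounded in $L^1_tL^\infty_x$ near $O$. Moreover $u_\ep\to u$ in $L^2(I;L^6(2O))$. For a fixed function in $L^r$ with $r<\infty$, the $L^r$ norm on a ball of radius $\lambda$ tends to zero uniformly in the center. The first claim follows by dominated convergence.

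Let $s_\ep$ be the left endpoint of $I^\ep$, and let $N_\ep=\dive(u_\ep\otimes u_\ep-u\otimes u)$. Then
$$U_\ep-u=e^{(t-s_\ep)\Delta}(v_\ep-u)(s_\ep)-\cD\PP(\phi^2N_\ep)-\cD\PP((1-\phi^2)N_\ep).$$
By Lemma \ref{lemheat}, the times $t\leq s_\ep+\eta$ contribute at most $C(\eta+\lambda^2)^{1/4}$ to the norm of the first term. For $t\geq s_\ep+\eta$ this term tends to zero locally uniformly, because $(v_\ep-u)(s_\ep)\rightharpoonup0$. Since $\eta$ is arbitrary, its norm tends to zero by \eqref{tnbounds}.

By \eqref{lorentz}, $\phi^2N_\ep\to0$ in $L^1(I;L^{3/2,1})$, so Lemma \ref{lemheat} applies to the second term. For the third one, note that the kernel of $e^{t\Delta}\PP$ and its gradient are $O(|x|^{-3})$ away from $x=0$, uniformly in $t$. The tensor $u_\ep\otimes u_\ep-u\otimes u$ is bounded in $L^1(I\times\RR^3)$ and tends to zero in $L^1\loc$. After an integration by parts, the third term therefore tends to zero uniformly near $O$.
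\end{proof}

\section{Passing to the limit in the motion of the body}\label{seclim}

When we apply Proposition \ref{propkey} on an interval $I^\ep$, we move its left endpoint slightly to the right if necessary, so that it is an admissible time. This can be done while changing $\int_{I^\ep}|q_{c,\ep}|$ by $o(1)$ only.

\begin{prop}\label{proptracer}
Assume \eqref{light}. Along a subsequence, $h_\ep\to h$ locally uniformly on $[0,T)$, and \eqref{tracer} holds on this interval. Moreover, $h_\ep'\to h'$ in $L^1\loc$ on an open subset of $(0,T)$ of full measure.
\end{prop}

\begin{proof}
We start with a local estimate. Let $(t,x)$ be a regular point with $0<t<T$, let $c=u(t,x)$ and let $\eta>0$. Choose a cylinder $I\times O$ centered at $(t,x)$, with $I\subset(0,T)$, such that $I\times\overline{2O}$ consists of regular points and $|u-c|\leq\eta$ there. Suppose that $I^\ep\subset I$ and $h_\ep(I^\ep)\subset O$. By Proposition \ref{propdefect}, Lemma \ref{lemlocal} applies. With $\sigma=\sigma_0$, this lemma and \eqref{tnbounds} give $\tn{U_\ep-c}\leq C\eta|I^\ep|+o(1)$. The other terms on the right of \eqref{key} tend to zero, by the same lemma, \eqref{light} and the boundedness of $e_c$. Hence
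\begin{equation}\label{local}
\int_{I^\ep}|h_\ep'-c|\leq C\eta|I^\ep|+o(1),
\end{equation}
where $C$ depends only on $\kappa$.

By Theorem \ref{thlength}, the graphs of $h_\ep$ over $[0,T]$ have bounded length. Parametrize them with constant speed by $r\in[0,1]\mapsto(\cT_\ep(r),X_\ep(r))$. A subsequence converges uniformly to a Lipschitz curve $(\cT,X)$, where $\cT$ is nondecreasing, $\cT(0)=0$ and $\cT(1)=T$. We claim that
\begin{equation}\label{ode}
X'=u(\cT,X)\,\cT'\qquad\text{almost everywhere on }\{\cT<T\},
\end{equation}
the right-hand side being zero where $\cT'=0$. There are three cases.

\emph{Initial time.} If $\cT(r)=0$, then Theorem \ref{thlength}, \eqref{light} and \eqref{limsup} give, for every small $\eta>0$,
$$|X(r)|\leq\limsup_{\ep\to0}\int_0^\eta|h_\ep'|\leq C\bigl(\eta^{\frac14}+\|u_0\|_2^2-\|u(\eta)\|_2^2\bigr).$$
The right-hand side tends to zero with $\eta$, because $u$ is weakly continuous. So $X=0$ on the interval $\{\cT=0\}$.

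\emph{Regular points.} Suppose that $(\cT(r),X(r))$ is regular, and let $c$ be the value of $u$ there. Given $\eta$, we can apply \eqref{local} with $I^\ep=[\cT_\ep(r),\cT_\ep(r')]$ for all $r'>r$ close enough to $r$. In the limit,
$$\bigl|X(r')-X(r)-c\,(\cT(r')-\cT(r))\bigr|\leq C\eta\,(\cT(r')-\cT(r)).$$
This proves \eqref{ode} if the curve is differentiable at $r$.

\emph{Singular points.} Let $A$ be the set of $r$ such that $0<\cT(r)<T$ and $(\cT(r),X(r))\in\Sigma$. By Proposition \ref{propdefect} and \cite{CKN}, the image of $A$ is $\mathcal H^1$-negligible. The area formula for Lipschitz curves then gives $\int_A|(\cT',X')|\,dr=0$. So both sides of \eqref{ode} vanish almost everywhere on $A$.

This proves \eqref{ode}. In particular, on $\{\cT<T\}$ the function $X$ is constant on every interval where $\cT$ is constant. Hence $X=h\circ\cT$ for a continuous function $h$ on $[0,T)$. Integrating \eqref{ode} and changing variables by $s=\cT(r)$, we obtain \eqref{tracer}. The locally uniform convergence follows from
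$$(h_\ep-h)\circ\cT_\ep=X_\ep-X+h\circ\cT-h\circ\cT_\ep .$$

Finally, the set of $t\in(0,T)$ such that $(t,h(t))$ is regular is open. It has full measure because $\mathcal H^1(\Sigma\cap\{t<T\})=0$. Given $\eta$, a compact interval in this set can be divided into finitely many intervals to which \eqref{local} applies and on which $|h'-c|\leq\eta$. Summing and letting $\eta\to0$ gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
By \eqref{energy} and \eqref{rigid}, $m_\ep|q_\ep|^2\leq C$. Hence $\tau_\ep|q_\ep|\leq Cm_\ep^{1/2}/\ep\to0$ uniformly in time, and \eqref{light} holds for every $T$. We apply Lemma \ref{lemconv} and Propositions \ref{propdefect} and \ref{proptracer}, and extract a diagonal subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmass}]
The convergence \eqref{conv} is given by Lemma \ref{lemconv}.

\emph{Case (iii).} Apply \eqref{key} on an arbitrary interval $[0,T]$, with $\sigma=\sigma_0$ and $c=\ell_0$. The quantities $\tn{U_\ep-c}$ and $\int n_{c,\ep}$ are bounded. So is $e_c(0)$, since $m_\ep$ is bounded if $\ell_0\neq0$. Dividing by $\tau_\ep$, we get
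$$\sup_{[0,T]}|h_\ep'-\ell_0|\leq C|q_\ep(0)-(\ell_0,0)|+\frac C{\tau_\ep}\to0 .$$

In the two other cases, \eqref{eneq} and \eqref{limsup} imply that $\na u_\ep\to\na u$ strongly in $L^2((0,T)\times\RR^3)$. By Theorem \ref{thlength}, $\int_0^T|q_\ep|\leq C$, so the curves $h_\ep$ stay in a fixed ball. Lemma \ref{lemlocal} therefore applies to all subintervals of $[0,T]$.

\emph{Case (i).} Let $\eta>0$ be small. For each $t\in[0,T]$ there is $t_0\in[0,t]$ with $t-t_0\leq\eta$ and $|q_\ep(t_0)|\leq C/\eta$; we take $t_0=0$ if $t\leq\eta$. Theorem \ref{thlength} gives
$$\limsup_{\ep\to0}\tau_\ep\sup_{[0,T]}|q_\ep|\leq C\Bigl(\eta^{\frac14}+\sup_{|I|\leq\eta}\int_I\|\na u\|_2^2\Bigr).$$
Letting $\eta\to0$, we obtain \eqref{light}. So Proposition \ref{proptracer} applies, and it remains to show that $h_\ep'$ does not concentrate.

On an interval $I=[t_0,t_1]\subset[0,T]$, write $u=W-\cD\PP(u\cdot\na u)$ with $W=e^{(t-t_0)\Delta}u(t_0)$. Lemma \ref{lemheat} bounds both $\tn{u-W}$ and $\int_I\|u-W\|_\infty$ by $C\int_I\|\na u\|_2^2$. By \eqref{caloric}, $\tn W\leq C\lambda^{1/2}+C\int_I\|W\|_\infty$. Then \eqref{key} with $c=0$ and Lemma \ref{lemlocal} give
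$$\limsup_{\ep\to0}\int_I|h_\ep'|\leq C\int_I\bigl(\|u\|_\infty+\|\na u\|_2^2\bigr).$$
By Proposition \ref{proptracer}, $h_\ep'\to h'$ in $L^1$ outside a finite union of intervals of arbitrarily small total length. Applying the last inequality to these intervals proves the convergence in $L^1(0,T)$.

\emph{Case (ii).} By Theorem \ref{thlength}, $h_\ep'$ is bounded. So $h_\ep\to h$ uniformly along a subsequence. Fix $\sigma\leq\sigma_0$ and let $\lambda=\ep/\sigma$. On $[0,T]$, Lemma \ref{lemheat} gives $\limsup\tn{U_\ep}\leq C$. Then \eqref{key} with $c=0$ and Lemma \ref{lemlocal} yield
\begin{equation}\label{ambient}
\limsup_{\ep\to0}\tn{u_\ep-u}\leq C\sigma^{\frac12},
\end{equation}
with $C$ independent of $\sigma$.

We use a truncation of the Stokes flow around a translating sphere. Let $\xi$ be a unit vector, $y=x-h_\ep$ and $\theta=\chi(2y/\lambda)$. Set
$$
\varphi=\curl\bigl(\theta\,\alpha(|y|)\,\xi\times y\bigr),\qquad
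\alpha(r)=\begin{cases}\frac12&\text{if }r\leq\ep,\\[2pt] \frac{3\ep}{4r}-\frac{\ep^3}{4r^3}&\text{if }r\geq\ep,\end{cases}
\qquad\varpi=\frac{3\ep\,\theta\,\xi\cdot y}{2|y|^3}.
$$
The field $\varphi$ is Lipschitz, equals $\xi$ on the ball, and satisfies $|\varphi|\leq C\min(1,\ep/|y|)$. For $\ep<|y|<\lambda/2$, the pair $(\varphi,\varpi)$ is the classical Stokes solution. Its traction on the sphere is constant: $(2D\varphi-\varpi\,\mathrm{Id})\,y/\ep=-3\xi/(2\ep)$. In the fluid, let $k=-\Delta\varphi+\na\varpi$. This field is supported in $\{\lambda/2\leq|y|\leq\lambda\}$, is bounded by $C\ep\lambda^{-3}$, and has integral $-6\pi\ep\xi$. An integration by parts gives
\begin{align*}
2\int Du_\ep:D\varphi&=6\pi\ep\,\xi\cdot h_\ep'+\int k\cdot u_\ep\\
&=6\pi\ep\,\xi\cdot\bigl(h_\ep'-u(t,h_\ep)\bigr)+\int k\cdot\bigl(u_\ep-u(t,h_\ep)\bigr).
\end{align*}
By \eqref{tnbounds}, \eqref{ambient} and $u\in L^1(0,T;C_0)$, the last integral has norm at most $\ep(C\sigma^{1/2}+o(1))$ in $L^1(0,T)$. The other terms of \eqref{weak} satisfy
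\begin{gather*}
\Bigl|\int\varrho_\ep u_\ep\cdot\varphi-m_\ep h_\ep'\cdot\xi\Bigr|\leq C\ep\lambda^{\frac12},\\
\Bigl|\int\varrho_\ep u_\ep\cdot(\pat\varphi+u_\ep\cdot\na\varphi)\Bigr|=\Bigl|\int\bigl((u_\ep-h_\ep')\cdot\na u_\ep\bigr)\cdot\varphi\Bigr|\leq C_\sigma\ep\,n_{0,\ep}.
\end{gather*}
In the second line we used that $\na\varphi=0$ in the ball, that $\|\varphi\|_3\leq C\lambda$, and \eqref{rigid}. We integrate \eqref{weak} in time, divide by $\ep$ and use Lemma \ref{lemlocal}. This gives
$$
\limsup_{\ep\to0}\sup_{t\leq T}\Bigl|\tau_\ep\bigl(h_\ep'(t)-h_\ep'(0)\bigr)+6\pi h_\ep(t)-6\pi\int_0^tu(s,h_\ep(s))\,ds\Bigr|\leq C\sigma^{\frac12}.
$$
The left-hand side does not depend on $\sigma$, so it is zero. By dominated convergence, $u(s,h_\ep(s))\to u(s,h(s))$ in $L^1(0,T)$. Hence $h_\ep'$ converges uniformly, and $\tau(h'(t)-\ell_0)=6\pi\int_0^t(u(s,h)-h')\,ds$.
\end{proof}

\begin{remark}
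We close with what is not proved here. For masses between $\ep^2$ and $\ep$, we do not know whether \eqref{eneq} can be dispensed with. Our estimates do not exclude that a concentration of dissipation at a singular point of $u$ gives such a body enough momentum to coast over a distance of order one. We have also not determined the limit orientation of a non-spherical body, nor its motion at the critical mass $m_\ep\sim\ep$.
\end{remark}

\end{document}
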